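\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corol}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newenvironment{proof}{\noindent{\bf Proof:\ }}{\hfill$\Box$\medskip}

\newcommand{\Ot}{\tilde{O}}
\newcommand{\eps}{\epsilon}
\newcommand{\PP}{{\cal P}}
\newcommand{\AL}{{\cal A}}
\newcommand{\GG}{{\cal G}}
\newcommand{\detour}{{\rm detour}}
\newcommand{\gap}{{\rm gap}}
\newcommand{\score}{{\rm score}}
\newcommand{\tp}{{\rm top}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\GREEDY}{\mbox{\bf greedy-bridge}}
\newcommand{\TERM}{\mbox{\bf terminal-dist}}
\newcommand{\ALLDIST}{\mbox{\bf all-dist}}
\newcommand{\TREEDIST}{\mbox{\bf tree-dist}}
\newcommand{\ind}{\hspace*{1.5em}}

\begin{document}

\title{Differentially Private All Pairs Distances\\ from Greedy Bridging Sets}
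\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We give new $(\eps,\delta)$-differentially private algorithms for releasing
the distances in a public graph, directed or undirected, whose non-negative
edge weights are private. They run in polynomial time and need no bound on
the weights.

\medskip\noindent
The first algorithm releases the distances between any $k$ given vertices with
additive error $\Ot(\sqrt k/\eps)$, instead of $\Ot(k/\eps)$. The exponent of
$k$ is optimal.

\medskip\noindent
The second algorithm releases {\em all\/} the distances in an $n$-vertex graph
with error $\Ot(n^{1/3}/\eps)$. This breaks the $\Ot(\sqrt n/\eps)$ bound of
Chen et al.\ and of Fan, Li and Li. A version for pure differential privacy,
with no running time guarantee, lowers the error from $\Ot(n^{2/3}/\eps)$ to
$\Ot(\sqrt n/\eps)$.

\medskip\noindent
The third algorithm has error $\Ot(\sqrt\tau/\eps)$ on graphs with a tree
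decomposition of width $\tau$, and hence $\Ot(n^{1/4}/\eps)$ on planar graphs
and on graphs that exclude a fixed minor. These exponents are optimal too.
\end{abstract}

\section{Introduction}

Releasing the distances of a weighted graph is a basic problem in private data
analysis. In the model introduced by Sealfon \cite{Sea16}, a graph $G=(V,E)$ on
$n$ vertices is known to everyone, but its edge weights are secret. Think of a
road map whose travel times are computed from the trips of individual drivers.
Two weight functions are neighbors if their $\ell_1$ distance is at most~1. We
want a differentially private algorithm that estimates the distance between
every two vertices, with the largest additive error as small as possible.

Sealfon observed that adding noise to each edge gives an error of
$\Ot(n/\eps)$.\footnote{The $\Ot$ notation hides powers of $\log(n/\delta)$, or
of $\log n$ when $\delta=0$.} He obtained better bounds for trees and for
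bounded weights. The first sublinear bounds for general graphs are due to Chen,
Ghazi, Kumar, Manurangsi, Narayanan, Nelson and Xu \cite{CGK+23} and,
independently, to Fan, Li and Li \cite{FLL22}. Both achieve an error of
$\Ot(\sqrt n/\eps)$ with $(\eps,\delta)$-privacy. Chen et al.\ also achieve
$\Ot(n^{2/3}/\eps)$ with pure privacy, i.e., with $\delta=0$. For weights bounded
by a constant they improve the two exponents to about $0.414$ and $0.562$. These
are the best upper bounds for general graphs known to us.

On the other side, Chen et al.\ proved that an error of $\Omega(n^{1/6})$ is
unavoidable. Bodwin, Deng, Gao, Hoppenworth, Upadhyay and Wang \cite{BDG+24}
raised this to $n^{1/4}$, up to logarithmic factors. An error of
$\Ot(n^{1/4}/\eps)$ is attainable when the shortest paths are public and only
the values summed along them are private (Deng, Gao, Upadhyay and Wang
\cite{DGUW23}). In Sealfon's problem, however, the secret weights also determine
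the paths. Can the $\sqrt n$ bound be improved in that case?

We show that it can. All the distances can be released with error
$\Ot(n^{1/3}/\eps)$ under $(\eps,\delta)$-privacy, and with error
$\Ot(\sqrt n/\eps)$ under pure privacy. The weights are arbitrary, and yet both
exponents are smaller than those previously obtained for bounded weights.

Both results come from an algorithm for the distances between $k$ given
{\em terminals}. The earlier algorithms solve this subproblem by adding noise to
each of the $k^2$ distances. As a single edge may affect all of them, the error
is $\Ot(k/\eps)$, or $\Ot(k^2/\eps)$ under pure privacy. We reduce these bounds
to $\Ot(\sqrt k/\eps)$ and $\Ot(k/\eps)$. The first of the new bounds has the
optimal exponent.

The same algorithm settles the problem, up to logarithmic factors, for planar
graphs. Dinitz, Fan, Liu, Upadhyay and Zou \cite{DFL+25} used recursive
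separators to obtain, for fixed $\eps$ and weights at most~$M$, an error of
$\Ot((nM)^{1/3})$ on graphs that exclude a fixed minor, and of
$\Ot(n^{1/4}\sqrt M)$ on grids. We obtain $\Ot(n^{1/4}/\eps)$ on all these graphs,
with no dependence on~$M$. More generally, the error is $\Ot(\sqrt\tau/\eps)$ for
treewidth~$\tau$. Matching lower bounds hold on planar graphs. For general
graphs we do not close the gap: the exponent now lies between $1/4$ and $1/3$.

Our starting point is the {\em bridging set\/} technique of Zwick \cite{Zwi02}.
He computes distances by a logarithmic number of rectangular distance products.
The middle index of each product ranges over a bridging set, a small set of
vertices through which the relevant shortest paths can be routed, and these sets
shrink geometrically. For Zwick, the pairs that need a bridge are those joined by
paths with many edges, and what is saved is time. For us, the pairs that need a
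bridge are those whose paths are {\em popular}, and what is saved is privacy.

Suppose that some vertex lies on, or almost on, the shortest paths of many more
than $k$ pairs of terminals. All these distances then follow from the $2k$
distances to and from that vertex, so we put it in the bridging set. After $k/16$
such choices, every vertex is relevant to only $O(k)$ unbridged pairs. Their
distances can be released with noise of order~$\sqrt k$. The distances to and from
the bridging set form smaller, rectangular, problems of the same kind.

The difficulty is that we cannot afford to reveal which pairs are bridged. We
therefore use the distance product through the bridging set only as a public
{\em cap}, and release the minimum of the true distance and the cap. For a bridged
pair this minimum is the cap itself, and so does not depend on the secret weights.
For every pair it is close to the true distance.

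Several ingredients are borrowed. Covering pairs of vertices greedily by hubs goes
back to Cohen, Halperin, Kaplan and Zwick \cite{CHKZ03}. Greedy covering with the
exponential mechanism \cite{MT07} was used by Gupta, Ligett, McSherry, Roth and
Talwar \cite{GLM+10}. The reduction from all pairs to random terminals is that of
\cite{CGK+23,FLL22}, and rests on the sampling argument of Ullman and Yannakakis
\cite{UY91}. The reduction for small treewidth follows the separator approach of
\cite{DFL+25}. What is new is the algorithm for terminals.

Section~\ref{S-priv} fixes the model. Sections~\ref{S-bridge} and~\ref{S-cap}
introduce the two tools, bridging sets and capped distances, and
Section~\ref{S-term} combines them into the algorithm for terminals. General
graphs are treated in Section~\ref{S-general}, small treewidth in
Section~\ref{S-tree}, and pure privacy in Section~\ref{S-pure}.
Section~\ref{S-lower} contains the lower bound, and Section~\ref{S-concl} lists
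what remains open.

\section{Private release of distances}
\label{S-priv}

Let $G=(V,E)$ be a public simple graph, directed or undirected, with $n\ge4$
vertices. For $w:E\to\mathbb{R}_{\ge0}$, let $d_w(s,t)$ be the distance from $s$
to~$t$. We drop the subscript when $w$ is the input. Whether $d(s,t)$ is finite is
public, and infinite distances are always reported exactly. For $X,Y\subseteq V$,
let $\PP(X,Y)$ be the set of pairs in $X\times Y$ at finite distance. As shortest
paths may be taken to be simple, every such pair $q$ satisfies
\begin{equation}\label{E-lip}
|d_w(q)-d_{w'}(q)|\;\le\;\|w-w'\|_1 .
\end{equation}

\begin{definition}[Privacy and error]
An algorithm $\AL$ is {\em $(\eps,\delta)$-private\/} if
$\Pr[\AL(w)\in O]\le e^\eps\Pr[\AL(w')\in O]+\delta$ for every event $O$ and all
$w,w'$ with $\|w-w'\|_1\le1$. It has {\em error\/} $\alpha$ if, for every $w$, with
probability at least $1-1/n$ all its estimates are within $\alpha$ of the
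corresponding distances.
\end{definition}

We assume that $0<\eps\le1$ and, except where pure privacy is discussed, that
$0<\delta\le1/2$. As is customary, running times treat real arithmetic and
sampling from standard distributions as basic operations.

Let $D_\lambda$ denote the R\'enyi divergence of order $\lambda$. We write
$\mu\approx_\rho\nu$ if $D_\lambda(\mu\|\nu)\le\lambda\rho$ for all $\lambda>1$. The
following facts are from Bun and Steinke \cite{BS16}.

\begin{lemma}\label{L-renyi}
\begin{itemize}
\item[(i)] If the densities of $\mu$ and $\nu$ are everywhere within a factor of
$e^{\eps_0}$ of each other, then $\mu\approx_{\eps_0^2/2}\nu$.
\item[(ii)] $N(a,\sigma^2I)\approx_\rho N(a',\sigma^2I)$, where
$\rho=\|a-a'\|_2^2/(2\sigma^2)$.
\item[(iii)] Suppose that two processes produce sequences of outputs and that,
given any common history, their $i$-th outputs are related by $\approx_{\rho_i}$.
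Then the two sequences are related by $\approx_{\sum_i\rho_i}$, and so are their
images under any map.
\item[(iv)] If $\mu\approx_\rho\nu$, then $\mu(O)\le e^{\eps'}\nu(O)+\delta'$ for
every event $O$ and every $0<\delta'<1$, where
$\eps'=\rho+2\sqrt{\rho\ln(1/\delta')}$.
\end{itemize}
\end{lemma}

We use a variant of their approximate concentrated privacy that keeps track of the
distance between the two inputs.

\begin{definition}[Concentration]
An algorithm $\AL$ is {\em $(\rho,\beta)$-concentrated\/} if for all $w,w'$ with
$\eta=\|w-w'\|_1\le1$ there is a distribution $\nu$, at total variation distance at
most $\beta$ from $\AL(w')$, such that $\AL(w)\approx_{\rho\eta^2}\nu$.
\end{definition}

\begin{lemma}\label{L-convert}
If $\rho\le\eps^2/(9\ln(2/\delta))$ and $\beta\le\delta/6$, then every
$(\rho,\beta)$-concentrated algorithm is $(\eps,\delta)$-private.
\end{lemma}

\begin{proof}
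Apply Lemma~\ref{L-renyi}$(iv)$ with $\delta'=\delta/2$. As $\eps'\le\eps$, we get
$\Pr[\AL(w)\in O]\le e^\eps(\Pr[\AL(w')\in O]+\beta)+\delta/2$. Finally,
$e^\eps\beta\le\delta/2$.
\end{proof}

\section{Constructing bridging sets privately}
\label{S-bridge}

Let $q=(s,t)$ be a pair at finite distance, let $v\in V$, and let $B\subseteq V$.
Define
$$\detour(q,v)=d(s,v)+d(v,t)-d(s,t),\qquad
\gap_B(q)=\min_{v\in B}\,\detour(q,v),$$
where an empty minimum is $+\infty$. Both quantities are non-negative. Whether they
are infinite does not depend on $w$. By (\ref{E-lip}), when finite they change by
at most $3\|w-w'\|_1$ if $w$ is replaced by~$w'$.

\begin{definition}[Bridging sets]
A set $B$ is {\em $(\theta,K)$-bridging\/} for a set of pairs $\PP$ if, for every
$v\in V$, fewer than $K$ pairs $q\in\PP$ satisfy both $\gap_B(q)\ge\theta$ and
$\detour(q,v)\le1$.
\end{definition}

Unlike in \cite{Zwi02}, many pairs may be left unbridged, as long as they do not
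crowd around any one vertex. Note that a superset of a $(\theta,K)$-bridging set is
again $(\theta,K)$-bridging.

The natural greedy rule picks the vertex that bridges the most new pairs. This
count is too sensitive to be used privately, as a tiny change of one weight may
alter it by $|\PP|$. Algorithm \GREEDY, shown in Figure~\ref{F-greedy}, uses an
order statistic instead. (If $|\PP|<K$, all scores are taken to be~0.)

\begin{figure}[t]
\begin{center}
\framebox{\parbox{5.7in}{
{\tt algorithm} $\GREEDY(\PP,K,r,\eps_0,\theta)$\\[4pt]
$B\gets\emptyset$\\
{\tt repeat} $r$ {\tt times}\\
\ind{\tt for every} $v\in V$ {\tt do}\\
\ind\ind $x\gets$ the $K$-th largest, over $q\in\PP$, of
$\min\{\gap_B(q)-\frac\theta2\,,\ \frac\theta2-\detour(q,v)\}$\\
\ind\ind $\score(v)\gets\max\{x,0\}$\\
\ind draw $v\in V$ with probability proportional to $\exp(\eps_0\,\score(v)/6)$\\
\ind $B\gets B\cup\{v\}$\\
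{\tt return} $B$}}
\end{center}
\caption{\label{F-greedy}Choosing a bridging set with the exponential mechanism.}
\end{figure}

\begin{lemma}\label{L-greedy}
Let $0<\beta_0<1$, let $\theta=2+12\ln(n/\beta_0)/\eps_0$, and suppose that
$(r+1)K>|\PP|$. Say that a round of \GREEDY\ {\em fails\/} if some vertex has score
at least $\theta/2-1$ but the vertex drawn has score~0. Then:
\begin{itemize}
\item[(i)] Given the earlier draws, the probabilities of any draw under $w$ and
under $w'$ are within a factor of $\exp(\eps_0\|w-w'\|_1)$ of each other.
\item[(ii)] Each round fails with probability at most $\beta_0$.
\item[(iii)] If no round fails, the set returned is $(\theta,K)$-bridging
for~$\PP$.
\end{itemize}
\end{lemma}

\begin{proof}
Minima, maxima and order statistics change by no more than their arguments do.
Thus each score changes by at most $3\|w-w'\|_1$. The weight of each vertex, and
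the sum of these weights, therefore change by a factor of at most
$\exp(\eps_0\|w-w'\|_1/2)$. This gives~$(i)$. The probability of a failure is at
most $n\exp(-\eps_0(\theta/2-1)/6)=\beta_0$, which gives~$(ii)$.

For $(iii)$, suppose that at the end there are a vertex $v$ and $K$ pairs $q$ with
$\gap_B(q)\ge\theta$ and $\detour(q,v)\le1$. Gaps only decrease as $B$ grows, so
$v$ had score at least $\theta/2-1$ in every round. As no round failed, every
vertex drawn had a positive score. Hence, in every round, at least $K$ pairs had
their gap reduced from above $\theta/2$ to below $\theta/2$. This happens to a pair
at most once, and it never happened to the $K$ pairs we started with. It follows
that $|\PP|\ge(r+1)K$, a contradiction.
\end{proof}

\section{Capped distances}
\label{S-cap}

We next show how a bridging set hides the pairs that it bridges. It is convenient
to work with estimates that err in one direction only.

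\begin{definition}[Estimates]
A matrix $F$ indexed by $X\times Y$ is a {\em $W$-estimate\/} if
$d(s,t)-W\le F(s,t)\le d(s,t)$ for all $s\in X$ and $t\in Y$.
\end{definition}

Let $F_1$ and $F_2$ be matrices indexed by $X\times B$ and $B\times Y$. Their
distance product is the matrix
$(F_1\star F_2)(s,t)=\min_{v\in B}\{F_1(s,v)+F_2(v,t)\}$. Given $\theta>0$, define
the {\em cap\/} $C$, and the {\em capped distances\/} $g_u$ of a weight function
$u$, by
$$C(q)=(F_1\star F_2)(q)-\theta-1,\qquad g_u(q)=\min\{d_u(q),\,C(q)\},\qquad
q\in\PP(X,Y).$$
The cap is held fixed when $u$ varies. If $B=\emptyset$, then $C=+\infty$ and
$g_u=d_u$.

\begin{lemma}\label{L-cap}
Suppose that $F_1$ is a $W_1$-estimate and $F_2$ is a $W_2$-estimate, both with
respect to~$w$. Then:
\begin{itemize}
\item[(i)] $d(q)-(W_1+W_2+\theta+1)\le g_w(q)\le d(q)$, for every
$q\in\PP(X,Y)$.
\item[(ii)] If $\gap_B(q)<\theta$, then $C(q)<d(q)-1$.
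\item[(iii)] If $B$ is $(\theta,K)$-bridging for $\PP(X,Y)$ with respect to $w$,
and $\eta=\|w-w'\|_1\le1$, then $\|g_w-g_{w'}\|_2^2\le K\eta^2$.
\end{itemize}
\end{lemma}

\begin{proof}
By the triangle inequality, $(F_1\star F_2)(q)\ge d(q)-W_1-W_2$, which gives~$(i)$.
Since $F_1$ and $F_2$ never overestimate, $(F_1\star F_2)(q)\le d(q)+\gap_B(q)$,
which gives~$(ii)$.

To prove $(iii)$, call $q$ {\em affected\/} if $g_w(q)\ne g_{w'}(q)$. If
$\gap_B(q)<\theta$, then by $(ii)$ and (\ref{E-lip}) both $d_w(q)$ and $d_{w'}(q)$
exceed $C(q)$, so $q$ is not affected. Every affected pair thus has
$\gap_B(q)\ge\theta$.

For an affected pair $q$, let $P_q$ be a simple shortest path under whichever of
$w$ and $w'$ gives $q$ the smaller distance. Then
$$|g_w(q)-g_{w'}(q)|\;\le\;|d_w(q)-d_{w'}(q)|\;\le\;\sum_{e\in P_q}|w(e)-w'(e)| .$$
The length of $P_q$ under $w$ is at most $d_w(q)+1$, so every vertex $v$ of $P_q$
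has $\detour(q,v)\le1$. As $B$ is $(\theta,K)$-bridging, each vertex, and hence each
edge, lies on fewer than $K$ of the paths $P_q$. Summing over the affected pairs
gives $\|g_w-g_{w'}\|_1\le K\eta$. By (\ref{E-lip}) we also have
$\|g_w-g_{w'}\|_\infty\le\eta$. The product of these two bounds is the claim.
\end{proof}

\section{An algorithm for distances between terminals}
\label{S-term}

Algorithm \TERM, shown in Figure~\ref{F-term}, receives a public set $S$ of $k\ge1$
terminals and two parameters $0<\rho,\beta\le1/2$. It first builds sets
$B_0=S,B_1,\ldots,B_L$ of geometrically decreasing size. The pairs in
$B_i\times B_j$, for $0\le i,j<L$, form a {\em block}. The {\em level\/} of this
block is $\ell=\max\{i,j\}$, and its size is governed by $m=\min\{i,j\}$. The set
$B_{\ell+1}$ bridges all the blocks of level~$\ell$. The algorithm then estimates the
blocks, from the highest level down to the block $S\times S$. It uses the following
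public values:
$$L=\lfloor\log_{16}k\rfloor+1,\qquad k_j=\frac k{16^j},\qquad
r_\ell=\Big\lfloor\frac{k_\ell}{32L}\Big\rfloor,\qquad K_m=\lceil32Lk_m\rceil,$$
$$\rho_0=\frac\rho{2L^2},\qquad \beta_0=\frac\beta{2L^2n^2},\qquad
\eps_\ell=\sqrt{\frac{2\rho_0}{k_\ell}},\qquad
\theta_\ell=2+\frac{12\ln(n/\beta_0)}{\eps_\ell},$$
$$\sigma_m=\sqrt{\frac{K_m}{2\rho_0}},\qquad b_m=\sigma_m\sqrt{2\ln(2/\beta_0)} .$$

\begin{figure}[t]
\begin{center}
\framebox{\parbox{5.7in}{
{\tt algorithm} $\TERM(S,\rho,\beta)$\\[4pt]
$B_0\gets S$\\
{\tt for} $\ell\gets0$ {\tt to} $L-1$ {\tt do}\\
\ind $B_{\ell+1}\gets\emptyset$\\
\ind{\tt for every} $(i,j)$ with $\max\{i,j\}=\ell$ {\tt do}\\
\ind\ind $m\gets\min\{i,j\}$\\
\ind\ind $B_{\ell+1}\gets B_{\ell+1}\cup
\GREEDY(\PP(B_i,B_j),K_m,r_\ell,\eps_\ell,\theta_\ell)$\\[4pt]
{\tt for} $\ell\gets L-1$ {\tt downto} $0$ {\tt do}\\
\ind{\tt for every} $(i,j)$ with $\max\{i,j\}=\ell$ {\tt do}\\
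\ind\ind $m\gets\min\{i,j\}$\\
\ind\ind $C\gets F_{i,\ell+1}\star F_{\ell+1,j}-\theta_\ell-1$\\
\ind\ind{\tt for every} $q\in\PP(B_i,B_j)$ {\tt do}\
$F_{ij}(q)\gets\min\{d(q),C(q)\}+N(0,\sigma_m^2)-b_m$\\[4pt]
{\tt return} $F_{00}$}}
\end{center}
\caption{\label{F-term}Releasing the distances between terminals. The Gaussians are
independent. Entries of pairs at infinite distance are set to $+\infty$.}
\end{figure}

There are at most $2L$ blocks of level $\ell$, so
$|B_{\ell+1}|\le2Lr_\ell\le k_{\ell+1}$. As $k_L<1$, the set $B_L$ is empty. The
matrices $F_{iL}$ and $F_{Lj}$ are therefore empty, and the caps at level $L-1$ are
infinite. For every block we have $(r_\ell+1)K_m>k_\ell k_m\ge|B_i|\,|B_j|$, so
Lemma~\ref{L-greedy} applies to every call of \GREEDY.

Call a run {\em successful\/} if no round of \GREEDY\ fails, and if every Gaussian
drawn has absolute value at most the corresponding $b_m$. There are at most
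$L^2(n+n^2)$ rounds and Gaussians, and each goes wrong with probability at
most~$\beta_0$. Thus, for every input, a run is successful with probability at least
$1-\beta$.

\begin{lemma}\label{L-error}
Let $a_0,\ldots,a_{L-1}$ satisfy $a_{m+1}\le a_m/4$, and
$a_m\ge\theta_\ell+1+2b_m$ for all $\ell\ge m$. In a successful run:
\begin{itemize}
\item[(i)] $B_{\ell+1}$ is $(\theta_\ell,K_m)$-bridging for every block with
$\max\{i,j\}=\ell$ and $\min\{i,j\}=m$.
\item[(ii)] Every $F_{ij}$ is a $W$-estimate for some $W$, and $F_{00}$ is a
$4La_0$-estimate.
\end{itemize}
\end{lemma}

\begin{proof}
Part $(i)$ is Lemma~\ref{L-greedy}$(iii)$. For $(ii)$, let $W(m,L)=0$ and
$$W(m,\ell)=W(m,\ell+1)+W(\ell,\ell+1)+a_m,\qquad 0\le m\le\ell<L .$$
We claim that $F_{m\ell}$ and $F_{\ell m}$ are $W(m,\ell)$-estimates, by downward
induction on $\ell$. For either block, one of the two factors in the distance
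product is a $W(m,\ell+1)$-estimate and the other is a $W(\ell,\ell+1)$-estimate.
The noise and the shift together lower each capped distance by an amount between 0
and $2b_m$. The claim now follows from Lemma~\ref{L-cap}$(i)$.

Unrolling the recurrence gives
$W(m,\ell)\le La_m+\sum_{j=\ell}^{L-1}W(j,j+1)$. It follows, by downward induction
on $m$, that $W(m,m+1)\le2La_m$. Indeed,
$$W(m,m+1)\;\le\;La_m+2L\sum_{j>m}a_j\;\le\;La_m+\tfrac23La_m .$$
Finally, $W(0,0)\le La_0+2L\sum_{j\ge0}a_j\le4La_0$.
\end{proof}

This lemma explains the ratio 16. Errors may double from one level to the next, but
the noise added at the next level is four times smaller.

\begin{lemma}\label{L-private}
Algorithm \TERM\ is $(\rho,\beta)$-concentrated.
\end{lemma}

\begin{proof}
Fix $w$ and $w'$ with $\eta=\|w-w'\|_1\le1$. We regard all the vertices drawn, and
all the matrices $F_{ij}$, as outputs. The cap of a block is then determined by the
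earlier outputs.

Consider the following modified run on $w'$, which is used only in the analysis. On
reaching a block, it forms both $g_w$ and $g_{w'}$ with the current cap. If
$\|g_w-g_{w'}\|_2^2\le K_m\eta^2$, it adds the noise to $g_{w'}$ as usual.
Otherwise, it adds the noise to $g_w$. Let $\nu$ be the distribution of its outputs.

In a successful ordinary run on $w'$, the first case holds at every block. This
follows from Lemma~\ref{L-error} and from Lemma~\ref{L-cap}$(iii)$, with the roles
of $w$ and $w'$ exchanged. If the ordinary and the modified run use the same random
choices, they therefore agree with probability at least $1-\beta$.

Now compare the ordinary run on $w$ with the modified run, given any common history.
By Lemmas~\ref{L-greedy}$(i)$ and~\ref{L-renyi}$(i)$, a round of \GREEDY\ at level
$\ell$ costs $\eps_\ell^2\eta^2/2=\rho_0\eta^2/k_\ell$. The $r_\ell\le k_\ell$ rounds
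of one call thus cost at most $\rho_0\eta^2$. By Lemma~\ref{L-renyi}$(ii)$,
releasing a block costs at most $K_m\eta^2/(2\sigma_m^2)=\rho_0\eta^2$. There are
$L^2$ blocks, so by Lemma~\ref{L-renyi}$(iii)$ the total is at most $\rho\eta^2$.
\end{proof}

As $k_m\ge1$ for $m<L$, the conditions of Lemma~\ref{L-error} hold with
$a_m=\Gamma\sqrt{k_m}$, for some public
$\Gamma=O(L^{3/2}\log(n/\beta)/\sqrt\rho)$. The algorithm needs only exact
distances, sorting and sampling, so it runs in polynomial time. This proves:

\begin{theorem}\label{T-term}
Algorithm \TERM\ runs in polynomial time and is $(\rho,\beta)$-concentrated. With
probability at least $1-\beta$ it returns a $W$-estimate on $S\times S$, for a public
value
$$W=O\big(\sqrt{k/\rho}\;\log^{5/2}(2k)\,\log(n/\beta)\big).$$
\end{theorem}

Choosing $\rho$ as in Lemma~\ref{L-convert}, and $\beta=\min\{\delta/6,n^{-2}\}$, we
get:

\begin{corol}\label{C-term}
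The distances between $k$ given vertices of any graph can be released by a
polynomial time $(\eps,\delta)$-private algorithm with error $\Ot(\sqrt k/\eps)$.
\end{corol}

\section{An algorithm for general graphs}
\label{S-general}

Algorithm \ALLDIST, shown in Figure~\ref{F-all}, is the reduction of
\cite{CGK+23,FLL22} with our algorithm for terminals plugged in. It builds a directed
graph $\hat G$ from noisy edges and from shortcuts between random terminals. An
undirected edge of $G$ appears in $\hat G$ in both directions. We write
${\rm Lap}(b)$ for a Laplace variable of scale~$b$.

\begin{figure}[t]
\begin{center}
\framebox{\parbox{5.7in}{
{\tt algorithm} $\ALLDIST(h)$\\[4pt]
$S\gets$ the set of $\lceil4(n/h)\ln n\rceil$ vertices drawn uniformly and
independently\\
$F\gets$ an $(\eps/2,\delta)$-private $W$-estimate on $S\times S$\\
$\kappa\gets(8\ln n)/\eps$\\
{\tt for every} $e\in E$ {\tt do} add $e$ to $\hat G$ with weight
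$\max\{0,\,w(e)+{\rm Lap}(2/\eps)+\kappa\}$\\
{\tt for every} $q\in\PP(S,S)$ {\tt do} add the edge $q$ to $\hat G$ with weight
$\max\{0,\,F(q)+W\}$\\
{\tt return} the distances in $\hat G$}}
\end{center}
\caption{\label{F-all}Releasing all the distances.}
\end{figure}

\begin{lemma}\label{L-all}
Algorithm \ALLDIST\ is $(\eps,\delta)$-private. If $F$ is a $W$-estimate with
probability at least $1-n^{-2}$, then its error is at most $4h\kappa+W$.
\end{lemma}

\begin{proof}
The set $S$ does not depend on $w$, and the noisy edge weights are
$(\eps/2,0)$-private. Privacy thus follows by basic composition \cite{DR14}.

With probability at least $1-n^{-2}$, all the Laplace variables have absolute value
at most $\kappa$. Fix a simple shortest path for every pair at finite distance. A
given set of $h$ vertices is missed by $S$ with probability at most $n^{-4}$. Hence,
with probability at least $1-2n^{-2}$, each fixed path that has at least $h$ vertices
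has a terminal among its first $h$ vertices and among its last $h$ vertices. These
events hold, and $F$ is a $W$-estimate, with probability at least
$1-4n^{-2}\ge1-1/n$.

Then no edge of $\hat G$ is shorter than the true distance between its endpoints, so
no distance is underestimated. A noisy edge exceeds its true weight by at most
$2\kappa$, and a shortcut exceeds the true distance by at most $W$. On a fixed path
with at least $h$ vertices, replace the part between the first and the last terminal
by a shortcut. Every fixed path is now represented in $\hat G$ by at most $2h$ noisy
edges and at most one shortcut.
\end{proof}

By Corollary~\ref{C-term} we may take $W=\Ot(\sqrt{n/h}/\eps)$. The two terms
balance at $h=\lceil n^{1/3}\rceil$, and we obtain our main result.

\begin{theorem}\label{T-main}
All the distances in a directed or undirected graph on $n$ vertices, with arbitrary
non-negative weights, can be released by a polynomial time $(\eps,\delta)$-private
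algorithm with error $\Ot(n^{1/3}/\eps)$.
\end{theorem}

\section{Graphs of small treewidth}
\label{S-tree}

Suppose that we are given a tree decomposition of width $\tau\ge1$ of $G$, with edge
directions ignored. By a result of Bodlaender and Hagerup \cite{BH98}, it can be
converted in polynomial time into a rooted binary tree decomposition of width at most
$3\tau+2$ and depth $D=O(\log n)$. Let $N=n^{O(1)}$ be its number of nodes, and let
$S_x$ be the bag of node $x$.

For $v\in V$, let $\tp(v)$ be the highest node whose bag contains $v$. The tops of the
two endpoints of an edge are both ancestors of a node whose bag contains the edge. We
assign the edge to the deeper of these two tops. Let $G_x$ be the graph on $V$ formed
by the edges assigned to the subtree of $x$. For distinct nodes of the same depth,
these graphs have no common edge.

Algorithm \TREEDIST\ sets $\rho=\eps^2/(9\ln(2/\delta))$ and
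$\beta=\min\{\delta/6,1/n\}$. Independently for every node $x$ with a nonempty bag, it
runs $\TERM(S_x,\rho/(D+1),\beta/N)$ on $G_x$. Let $F_x$ be the result, and let
$W=\Ot(\sqrt\tau/\eps)$ be the largest of the bounds given by Theorem~\ref{T-term}.
The algorithm forms a directed graph $\hat G$ that has an edge $(u,v)$ of weight
$\max\{0,F_x(u,v)+W\}$ for all $x$ and all $u,v\in S_x$. It returns the distances
in~$\hat G$.

\begin{lemma}\label{L-split}
Every simple path $P$ in $G$ can be cut into at most $2(D+1)$ pieces such that, for
each piece, there is a node $y$ for which the piece lies in $G_y$ and has both
endpoints in $S_y$.
\end{lemma}

\begin{proof}
The nodes whose bags meet a given path form a connected part of the tree. Hence, if
$y$ is a top of minimum depth among the vertices of a path, the tops of all its
vertices lie in the subtree of $y$.

Let $z_0$ be a vertex of $P$ whose top has minimum depth. We cut the part of $P$ after
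$z_0$. The part before $z_0$ is symmetric. We keep the invariant that the vertices
after $z_i$ have their tops in the subtree of $\tp(z_i)$. Suppose that $z_i$ is not the
last vertex, and let $R$ be the path formed by the vertices after it. Let $y$ be a top
of minimum depth in $R$, and let $z_{i+1}$ be the last vertex of $R$ whose top is $y$.
All tops in $R$ lie in the subtree of $y$, so the invariant is preserved.

Every edge between $z_i$ and $z_{i+1}$ has an endpoint in $R$, and therefore belongs to
$G_y$. Clearly $z_{i+1}\in S_y$. The first edge after $z_i$ is contained in the bag of a
node in the subtree of $y$, and $\tp(z_i)$ is $y$ or an ancestor of $y$. Since the nodes
whose bags contain $z_i$ are connected, $z_i\in S_y$. Finally, the vertices after
$z_{i+1}$ have tops strictly below $y$. There are thus at most $D+1$ steps.
\end{proof}

\begin{theorem}\label{T-tree}
Given a tree decomposition of width $\tau$, algorithm \TREEDIST\ runs in polynomial
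time, is $(\eps,\delta)$-private, and has error $\Ot(\sqrt\tau/\eps)$.
\end{theorem}

\begin{proof}
Let $\eta=\|w-w'\|_1\le1$, and let $\eta_x$ be the $\ell_1$ distance between $w$ and
$w'$ on the edges of $G_x$. The $\eta_x$ of one depth sum to at most $\eta$, so
$\sum_x\eta_x^2\le(D+1)\eta^2$. Take the product of the distributions $\nu$ provided by
Lemma~\ref{L-private} for the individual runs. By Lemma~\ref{L-renyi}$(iii)$, it shows
that \TREEDIST\ is $(\rho,\beta)$-concentrated. Privacy follows from
Lemma~\ref{L-convert}.

With probability at least $1-\beta$, every $F_x$ is a $W$-estimate for $G_x$. As
distances in $G_x$ are no smaller than in $G$, no distance is then underestimated.
Applying Lemma~\ref{L-split} to a shortest path shows that none is overestimated by more
than $2(D+1)W$.
\end{proof}

For planar graphs, and for graphs that exclude a fixed minor, recursive use of the
separator theorems of Lipton and Tarjan \cite{LT79} and of Alon, Seymour and Thomas
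\cite{AST90} gives, in polynomial time, a tree decomposition of width $O(\sqrt n)$.

\begin{corol}\label{C-planar}
On planar graphs, and on graphs that exclude a fixed minor, all the distances can be
released by a polynomial time $(\eps,\delta)$-private algorithm with error
$\Ot(n^{1/4}/\eps)$.
\end{corol}

\section{Pure differential privacy}
\label{S-pure}

The proof of Lemma~\ref{L-private} charges unsuccessful runs to $\delta$. When
$\delta=0$, a block must be released privately even if the bridging set is bad. We
achieve this with the extension method of Borgs, Chayes, Smith and Zadik \cite{BCSZ18},
which we spell out for our case. We make no claim about running time in this section.

Fix a set of pairs $\PP$, a cap $C$ and a number $K$. Let $\GG$ be the set of weight
functions $u$ for which the pairs $q\in\PP$ with $d_u(q)<C(q)$ can be given simple
$u$-shortest paths that together use each edge at most $K$ times. The set $\GG$ does not
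depend on the input.

\begin{lemma}\label{L-extend}
For every $\eps_1>0$ there is a $(2\eps_1,0)$-private algorithm that, on every input
$w\in\GG$, returns $g_w$ with independent ${\rm Lap}(K/\eps_1)$ noise added to each
entry.
\end{lemma}

\begin{proof}
We may assume that $\GG$ is nonempty. Let $u,u'\in\GG$. If $g_{u'}(q)>g_u(q)$, then
$g_u(q)=d_u(q)<C(q)$. The pair $q$ thus has a path $P_q$ in the system of $u$, and
$$g_{u'}(q)-g_u(q)\;\le\;\sum_{e\in P_q}\max\{u'(e)-u(e),0\}.$$
The sum over all such pairs is at most $K\sum_e\max\{u'(e)-u(e),0\}$. Adding the
symmetric bound gives $\|g_u-g_{u'}\|_1\le K\|u-u'\|_1$.

For any input $w$ and any $z\in\mathbb{R}^\PP$, let
$$f_w(z)=\inf_{u\in\GG}\;
\exp\Big(\eps_1\|w-u\|_1-\frac{\eps_1}K\|z-g_u\|_1\Big).$$
If $w\in\GG$, then by the inequality just proved the infimum is attained at $u=w$, so
$f_w$ is proportional to the required Laplace density. For any $w$ and $w'$, the
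functions $f_w$ and $f_{w'}$ are everywhere within a factor of
$\exp(\eps_1\|w-w'\|_1)$ of each other. In particular, each $f_w$, which is continuous,
has a finite positive integral. The algorithm samples $z$ with density proportional to
$f_w$. The normalization costs one more factor of $\exp(\eps_1\|w-w'\|_1)$.
\end{proof}

\begin{theorem}\label{T-pure}
There are $(\eps,0)$-private algorithms that release the distances between $k$ given
vertices with error $\Ot(k/\eps)$, and all the distances with error
$\Ot(\sqrt n/\eps)$.
\end{theorem}

\begin{proof}
We modify \TERM\ as follows. Let $\beta=n^{-2}$ and $\eps_1=\eps/(3L^2)$. Use
$\eps_\ell=\eps_1/k_\ell$, with $\theta_\ell$ defined from $\eps_\ell$ as before, and
$b_m=(K_m/\eps_1)\ln(1/\beta_0)$. To release a block, run the algorithm of
Lemma~\ref{L-extend} with $K=K_m$ and subtract $b_m$ from each entry. A call of \GREEDY\
is $(\eps_1,0)$-private, by Lemma~\ref{L-greedy}$(i)$, and the release of a block is
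$(2\eps_1,0)$-private. The whole algorithm is therefore $(\eps,0)$-private.

Suppose that no round has failed, and that all the noise so far was within the bounds
$b_m$. Then the earlier matrices are estimates, as in Lemma~\ref{L-error}. By
Lemma~\ref{L-cap}$(ii)$, the pairs of the current block with $d(q)<C(q)$ have gap at
least $\theta_\ell$ with respect to $B_{\ell+1}$. The vertices on their shortest paths
have detour~0, and $B_{\ell+1}$ is $(\theta_\ell,K_m)$-bridging. Hence $w\in\GG$. The
noise on this block is thus Laplace noise, and each entry of it exceeds $b_m$ in absolute
value with probability $\beta_0$.

It follows that the run is successful with probability at least $1-\beta$.
Lemma~\ref{L-error} now applies with $a_m=\Gamma k_m$, where
$\Gamma=O(L^3\log n/\eps)$, which proves the first bound. The second bound follows from
Lemma~\ref{L-all} with $\delta=0$ and $h=\lceil\sqrt n\,\rceil$.
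\end{proof}

\section{A lower bound}
\label{S-lower}

We show that the exponents in Corollary~\ref{C-term}, Theorem~\ref{T-tree} and
Corollary~\ref{C-planar} are optimal. The exponent $1/4$ is due to Bodwin et al.\
\cite{BDG+24}, and we claim no novelty for it. The proof below follows their plan, a
layered graph and a trace bound. We include it because we need a single planar instance
that has few terminals and small treewidth.

\begin{theorem}\label{T-lower}
For every sufficiently large $k$ there is a planar graph with $\Theta(k^2)$ vertices and
treewidth less than $4k$, and a set of at most $3k$ terminals, such that every
$(1,1/2)$-private algorithm for the distances between the terminals has error
$\Omega(\sqrt{k/\log k})$. The graph may be taken to be directed or undirected.
\end{theorem}

\begin{proof}
The vertices are the points $(i,p)$ with $0\le i\le k$ and $0\le p<2k$. For
$1\le i\le k$, layer $i$ consists of the {\em flat\/} edges from $(i-1,p)$ to $(i,p)$ and
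the {\em rising\/} edges from $(i-1,p)$ to $(i,p+1)$. The straight line drawing is planar,
and the pairs of consecutive columns form a decomposition of width $4k-1$. Let
$M\le2k^2$ be the number of rising edges.

Let $\pi$ be a permutation of $\{1,\ldots,k\}$, to be fixed later, and let
$x\in\{0,1\}^M$. Flat edges have weight $4k^3$. A rising edge $e$ of layer $i$ has weight
$4k^3+(k+1)\pi(i)+x_e$. Consider the $k^2$ pairs that go from $(0,s)$ to $(k,s+a)$, where
$0\le s<k$ and $1\le a\le k$. A shortest path of such a pair has exactly $k$ edges, and
for every $x$ it rises exactly in the layers with $\pi(i)\le a$. The vector of these
distances is thus a public vector plus $Ax$, where $A$ is the incidence matrix of these
paths and the rising edges.

We first bound the singular values $\sigma_j$ of $A$. Their squares sum to the number of
ones in $A$, which is at least $k^3/2$. Their fourth powers sum to
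$\sum_{e,e'}N(e,e')^2$, where $N(e,e')$ is the number of paths that use both $e$ and $e'$.
Fix $e$. The paths through $e$ have distinct values of $a$, so the layer of $e$
contributes at most $k^2$. Consider a layer $\Delta\ge1$ steps away from that of $e$. Two
paths through $e$, with values $a\le a'$, can share a rising edge there only if none of the
$\Delta-1$ layers in between has $a<\pi(i)\le a'$. For a random $\pi$ this has probability
at most $(1-(a'-a)/k)^{\Delta-1}$. The expected contribution of the layer is therefore at
most
$$k\Big(1+2\sum_{j=1}^{k-1}(1-j/k)^{\Delta-1}\Big)\;\le\;k\,(1+2k/\Delta)\;\le\;3k^2/\Delta .$$
Summing over the layers and over $e$, we can fix $\pi$ so that
$\sum_j\sigma_j^4=O(k^4\log k)$. By H\"older's inequality, the nuclear norm of $A$ is
$$\|A\|_*=\sum_j\sigma_j\;\ge\;
\frac{(\sum_j\sigma_j^2)^{3/2}}{(\sum_j\sigma_j^4)^{1/2}}
\;=\;\Omega\big(k^{5/2}/\sqrt{\log k}\,\big).$$

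Now let $x$ be uniformly random and let $z$ be the output of a $(1,1/2)$-private
algorithm. Let $y=x-{\rm E}[x\mid z]$ and $\Sigma={\rm E}[yy^T]$. By privacy, any guess of
$x_e$ from $z$ and the other coordinates of $x$ is wrong with probability at least
$1/(2(1+\exp(1)))>1/8$. Any real valued predictor of $x_e$ from these data thus has mean
squared error at least $1/32$. If $u_e=1$, then $u^Ty$ is the error of such a predictor, so
$u^T\Sigma u\ge1/32$. Hence $\Sigma$ is positive definite. Taking $u$ proportional to
column $e$ of $\Sigma^{-1}$ gives $(\Sigma^{-1})_{ee}\le32$.

Every estimate of $Ax$ made from $z$ has expected squared error at least
${\rm E}\|Ay\|_2^2=\|A\Sigma^{1/2}\|_F^2$. Since
$\|A\|_*\le\|A\Sigma^{1/2}\|_F\|\Sigma^{-1/2}\|_F$, this is at least
$$\frac{\|A\|_*^2}{\tr(\Sigma^{-1})}\;\ge\;\frac{\|A\|_*^2}{32M}\;=\;\Omega(k^3/\log k).$$
On the other hand, suppose that the algorithm has error $\alpha$. Truncate its estimates of
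the entries of $Ax$ to $[0,k]$. As $n\ge k^2$, the expected squared error is then at most
$k^2(\alpha^2+1)$. It follows that $\alpha=\Omega(\sqrt{k/\log k})$.
\end{proof}

\section{Concluding remarks}
\label{S-concl}

For fixed $\eps$, and up to logarithmic factors, the error needed under
$(\eps,\delta)$-privacy is now known to be $\sqrt k$ for $k$ terminals, $\sqrt\tau$ for
treewidth $\tau$, and $n^{1/4}$ for planar graphs. For general graphs it lies between
$n^{1/4}$ and $n^{1/3}$. Which end is right?

By Theorem~\ref{T-lower}, a better general bound for terminals is not possible. The natural
place to look for an improvement is the other term in Lemma~\ref{L-all}, where a path of
$h$ edges is charged an error of order $h$. The noise along any one fixed path adds up to
only about $\sqrt h$, but a shortest path computation can seek out the edges whose noise is
favorable. An error of $\Ot(\sqrt h/\eps)$ for pairs joined by shortest paths of at most
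$h$ edges would suggest the exponent $1/4$.

Two questions remain for pure privacy. Can the bounds of Theorem~\ref{T-pure} be attained in
polynomial time? And is an error of order $\sqrt n$ necessary?

\end{document}
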